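\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eproof}{\hfill\rule{2.2mm}{3.0mm}\medskip}
\newcommand{\esubproof}{\hfill$\square$\medskip}
\newcommand{\Proof}{\noindent{\bf Proof.~~}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{exam}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On Spectral Cantor Measures in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a self-similar measure in $\R^d$ generated by maps $\rho(x+a)$, with
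arbitrary real digits $a$ and arbitrary weights. We prove that if $L^2(\mu)$ has an
orthonormal basis of exponentials, then $1/\rho$ is an integer, the digits are integral
along a flag of subspaces, and the open set condition holds. This extends the arithmetic
part of the {\L}aba--Wang conjecture to every dimension, and proves the Deng--Chen
conjecture for scalar matrices. Both were known for $d\leq 2$.
\end{abstract}

\maketitle

\section{Introduction}

Some singular measures admit Fourier series. A probability measure $\mu$ in $\R^d$ is
{\em spectral}, with {\em spectrum} $\Lambda\subset\R^d$, if the functions
$e(\lambda\cdot x)$, $\lambda\in\Lambda$, are an orthonormal basis of $L^2(\mu)$. Here
$e(t)=e^{2\pi it}$. The notion grew out of Fuglede's spectral sets \cite{Fug74}, and the
first Cantor measure with this property is due to Jorgensen and Pedersen \cite{JoPe98}.

Let $0<|\rho|<1$ and let $\D\subset\R^d$ be a set of $q\geq2$ digits. The iterated
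function system (IFS) $\phi_a(x)=\rho(x+a)$, $a\in\D$, and probability weights $p_a>0$
determine a unique probability measure
\begin{equation}\label{1.1}
   \mu=\sum_{a\in\D}p_a\,\mu\circ\phi_a^{-1}.
\end{equation}
Our question is what the existence of a spectrum for $\mu$ says about $\rho$ and $\D$.

The known constructions of spectra start from integer data. {\L}aba and Wang
\cite{LaWa02} showed that an integer compatible pair on the line gives a spectral measure,
and Dutkay, Haussermann and Lai \cite{DHL19} proved this in $\R^d$. {\L}aba and Wang
conjectured that on the line such arithmetic is also necessary: a spectral measure should
have equal weights, $1/\rho\in\Z$, and integer digits up to an affine map. (A further
clause of their conjecture, on tiling modulo $1/\rho$, is false; see \cite{AHL23}.) Deng
and Chen \cite{DeCh21} proved that the weights are equal, for self-affine measures in any
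dimension. They conjectured that the IFS must also satisfy the {\em open set condition},
which asks for a nonempty open set whose images under the $\phi_a$ are disjoint subsets
of itself.

On the line, the integrality of $1/\rho$ was obtained for two digits by Dai \cite{Dai12},
for consecutive digits by Dai, He and Lau \cite{DHL14}, and for integer digits by Lu
\cite{Lu26}. It was proved under hypotheses on the zeros of $\widehat\mu$ in
\cite{AnWa21,ALW26}. The strongest results so far are those of Li \cite{Li26} for $d=1$
and of Li and Wu \cite{LiWu26} for $d=2$.

\begin{theo}[Li; Li and Wu]\label{theo-1.1}
Let $d\leq2$ and suppose that the measure {\rm(\ref{1.1})} is spectral. Then
$1/\rho\in\Z$ and the open set condition holds. If $d=1$ then $\D-\D$ lies in a lattice.
\end{theo}

Li and Wu in fact prove the open set condition for every expanding $2\times2$ matrix.
Their argument uses the fact that an exceptional subspace of frequencies in the plane is a
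line, on which the one-dimensional theory applies. We remove the restriction on the
dimension from Theorem \ref{theo-1.1}. Write
$$
   b=1/\rho,\qquad \D_n=\D+b\D+\cdots+b^{n-1}\D.
$$

\begin{theo}\label{theo-1.2}
Let $d\geq1$ and suppose that the measure {\rm(\ref{1.1})} is spectral. Then
\begin{itemize}
\item[\rm(a)] $\rho=1/N$ for some $N\in\Z$.
\item[\rm(b)] There are linearly independent $\xi_1,\dots,\xi_r\in\R^d$ such that, for
every $n$ and all distinct $x,y\in\D_n$, the numbers
$\xi_1\cdot(x-y),\dots,\xi_r\cdot(x-y)$ are not all zero, and the first nonzero one is an
integer. Moreover $\{0\}\neq\xi_1\cdot(\D-\D)\subset\Z$.
\item[\rm(c)] The open set condition holds, and $\mu$ is the normalized Hausdorff measure
of dimension $\log q/\log|N|$ on the attractor.
\end{itemize}
\end{theo}

For $d\geq2$ the digits need not lie in a lattice (Example \ref{ex-3.1}), and (b) takes
the place of that conclusion.

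The main obstacle is the zero set of the {\em symbol}
$m_\D(\xi)=q^{-1}\sum_{a\in\D}e(\xi\cdot a)$, which may contain curved pieces with no
arithmetic structure. We say that $\lambda,\lambda'$ are {\em orthogonal at level}
$k\geq1$ if $m_\D(b^{-k}(\lambda-\lambda'))=0$. A set is {\em orthogonal} if any two of
its elements are orthogonal at some level. Every spectrum is such a set. A zero $\xi$ of
$m_\D$ is {\em cyclotomic} if $\sum e(\xi\cdot a)$ vanishes separately on each class of
the equivalence relation $\xi\cdot(a-a')\in\Q$. Such a zero is accounted for by vanishing
sums of roots of unity. Allowing only these zeros in the definitions above, we obtain
{\em cyclotomically orthogonal} pairs and sets. Our second theorem disposes of all other
zeros at the cost of a finite partition.

\begin{theo}\label{theo-1.3}
Let $b>1$ be rational. There is a $T=T(b,q)$ such that, for every $d$ and every set
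$\D\subset\R^d$ of $q$ digits, each orthogonal set is a union of at most $T$
cyclotomically orthogonal sets.
\end{theo}

Theorem \ref{theo-1.3} rests on R\'emond's generalized Vojta inequality \cite{Rem05},
which we apply to the edges of a complete graph. To deduce Theorem \ref{theo-1.2} we show
that, if (a) or (b) fails, a cyclotomically orthogonal set accounts for an arbitrarily
small part of a suitable Parseval sum. Rotations of finite order are covered as well.

\begin{theo}\label{theo-1.4}
Let $A$ be a real expanding $d\times d$ matrix with $A^n=bI$ for some $n\geq1$. If a
measure generated by the maps $A^{-1}(x+a)$, $a\in\D$, with positive weights is spectral,
then $b\in\Z$ and these maps satisfy the open set condition.
\end{theo}

Several ideas come from earlier work. Testing the basis against one distant digit is due
to Li \cite{Li26}. Lemma \ref{lem-2.2} adapts the limiting argument of
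\cite[\S2]{LiWu26}, and in \cite[\S3]{LiWu26} separation in the plane is likewise deduced
from rational-valued functionals. Combining logarithmic Fourier decay with Bessel's
inequality on shells goes back to \cite{Dai12,DHL14}. The proof of (b) is a linear
programming bound of Delsarte type, suggested by the rigidity of cube tilings
\cite{KiPr08}.

The proofs are in \S2. Examples, and the case of a general matrix, which we do not
settle, are discussed in \S3.

\section{Proofs of Theorems}

We begin with several lemmas. After translations we may assume $0\in\D$ and, for a
spectrum, $0\in\Lambda$. Give $\D$ the uniform probability measure, and let
$\HH=L^2(\D^{\mathbb N})$. For $\lambda\in\R^d$ define $u_k(\lambda)\in L^2(\D)$ and
$E_\lambda,E_\lambda^{>n}\in\HH$ by
$$
  u_k(\lambda)(a)=e(b^{-k}\lambda\cdot a),\qquad
  E_\lambda=\bigotimes_{k\geq1}u_k(\lambda),\qquad
  E_\lambda^{>n}=\bigotimes_{k>n}u_k(\lambda).
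$$
Then $\ip{E_\lambda}{E_{\lambda'}}=\prod_k m_\D(b^{-k}(\lambda-\lambda'))$. The product
converges absolutely, so it vanishes exactly when $\lambda,\lambda'$ are orthogonal at
some level. Fix a unit vector $w\in L^2(\D)$ of mean zero, and put
$$
   w_k(\omega)=w(\omega_k),\qquad \pi_k(\lambda)=|\ip{w_k}{E_\lambda}|^2 .
$$

\begin{lem}\label{lem-2.1}
Let $\Lambda\ni0$ be a spectrum of the measure {\rm(\ref{1.1})}. Then
\begin{itemize}
\item[\rm(a)] The weights are equal, $|\D_n|=q^n$ for all $n$, and
$\{E_\lambda\}_{\lambda\in\Lambda}$ is an orthonormal basis of $\HH$.
\item[\rm(b)] $\sum_{\lambda\in\Lambda}|\ip{1}{E_\lambda^{>n}}|^2=q^n$.
\item[\rm(c)] $\pi_k$ is a probability on $\Lambda$. If $\lambda\in\Lambda$ and
$\pi_k(\lambda)>0$, then $\lambda$ is orthogonal to $0$ at level $k$ and at no other
level.
\end{itemize}
\end{lem}

\Proof By \cite[Theorem 1.1]{DeCh21}, a spectral self-affine measure has equal weights,
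and its coding map, here $\omega\mapsto\sum b^{-k}\omega_k$, is injective off a null set.
(See also \cite[\S2.1]{LiWu26}.) This gives (a). Parseval's identity for the indicator of
a cylinder of length $n$ gives (b), and for $w_k$ it gives $\pi_k(\Lambda)=1$. If
$\pi_k(\lambda)>0$ then $\lambda\neq0$ and $m_\D(b^{-j}\lambda)\neq0$ for $j\neq k$, so
$m_\D(b^{-k}\lambda)=0$.
\eproof

In particular, for a spectral measure we may replace $(b,\D)$ by $(b^n,\D_n)$.

\begin{lem}\label{lem-2.2}
If the measure {\rm(\ref{1.1})} is spectral then $b\in\Q$.
\end{lem}

\Proof Suppose $b\notin\Q$. Let $R_j(\lambda)$ be the set of $\gamma\in\Lambda$
orthogonal to $\lambda$ at level $j$. Let $\Omega$ be the compact space of sequences
$(S;S_1,S_2,\dots)$ of subsets of $\Lambda$ with $0\in S$, in the product topology. Let
$\nu_k$ be the image of $\pi_k$ under
$\lambda\mapsto(R_k(\lambda);R_1(\lambda),R_2(\lambda),\dots)$. We restrict $k$ to a
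subsequence along which $\nu_k$ converges weakly to some $\nu$.

We attach finite data to each point of $\Omega$. By induction on dimension,
$S=S^1\cup\cdots\cup S^t$, where $S^i$ is not covered by finitely many proper affine
subspaces of its affine hull $L_i$. Write $a\sim_i a'$ if $\gamma\cdot(a-a')$ is constant
for $\gamma\in L_i$, and let $a_1,\dots,a_r$ represent the classes. Choosing one point at
a time outside finitely many hyperplanes of $L_i$, we find
$\gamma^i_1,\dots,\gamma^i_r\in S^i$ such that the sums
$\sum_l\gamma^i_l\cdot a_{\sigma(l)}$ are distinct for distinct permutations $\sigma$.
Then $\det[e(-\varepsilon\gamma^i_l\cdot a_{l'})]$ is a nontrivial exponential sum in
$\varepsilon$, so it is nonzero for all small $\varepsilon\neq0$. Consequently, if $k$ is
large and $\lambda$ is orthogonal to all the $\gamma^i_l$ at level $k$, then
\begin{equation}\label{2.1}
   \sum_{a\in B}e\bigl(b^{-k}(\lambda-\gamma^i_1)\cdot a\bigr)=0
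   \quad\mbox{for each class $B$ of $\sim_i$}.
\end{equation}
For $j\leq2t$, let $U_j$ be the span of $u_j(S_j)$, and choose a finite set
$F_j\subset S_j$ for which $u_j(F_j)$ spans $U_j$.

There are only countably many possible data. Hence for one choice the conditions
\begin{equation}\label{2.2}
   \{\gamma^i_l\}_{i,l}\subset S\subset\bigcup_iL_i,\qquad
   F_j\subset S_j\subset u_j^{-1}(U_j)\quad(j\leq2t)
\end{equation}
define a set of $\nu$-measure $\eta>0$. These conditions prescribe whether certain points
belong to $S$ and to $S_j$. Any finite number of the prescriptions define an open and
closed set, which has $\nu_k$-measure greater than $\eta/2$ for large $k$.

In particular, for some large $k$ there is a $\lambda_0$ which satisfies (\ref{2.1}) for
all $i$, and has $u_j(\lambda_0)\perp U_j$ for $j\leq2t$. By (\ref{2.1}) there are digits
$a^i\sim_i\tilde a^i$ with
$x_i:=(\lambda_0-\gamma^i_1)\cdot(a^i-\tilde a^i)\neq0$. Since $b\notin\Q$, we have
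$b^{-j_i}x_i\notin\Z$ for some $j_i\in\{2i-1,2i\}$. Put $J=\{j_1,\dots,j_t\}$ and
$$
   f_i=u_{j_i}(\gamma^i_1)\,({\bf 1}_{a^i}-{\bf 1}_{\tilde a^i}),\qquad
   f(\omega)=\prod_if_i(\omega_{j_i}).
$$
The vector $f_i$ is orthogonal to $u_{j_i}(\gamma)$ for every $\gamma\in L_i$, but not to
$u_{j_i}(\lambda_0)$. So the expansion of $f$ involves only $E_\gamma$ with
$\gamma\notin\bigcup L_i$. Take the partial inner product of this expansion with
$\bigotimes_{j\in J}u_j(\lambda_0)$. This turns $f$ into a nonzero constant, and it
annihilates $E_\gamma$ if $u_j(\gamma)\in U_j$ for some $j\in J$. We obtain a finite sum
$$
   g=\sum_{\gamma\in F}c_\gamma\bigotimes_{j\notin J}u_j(\gamma),\qquad
   \|1-g\|^2<\eta/2,
$$
in which every $\gamma\in F$ has $\gamma\notin\bigcup L_i$ and $u_j(\gamma)\notin U_j$
for all $j\in J$.

Now let $k$ be large. Let $Y$ be the set of $\lambda\in\Lambda\setminus F$ that are not
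orthogonal to any $\gamma\in F$ at any level in $J\cup\{k\}$. We have $\pi_k(F)=0$ by
Lemma \ref{lem-2.1}(c), so $\pi_k(Y)>\eta/2$ by (\ref{2.2}). Let $g_k$ be the average of
$g$ over $\omega_k$. Each $\lambda\in Y$ is orthogonal to each $\gamma\in F$ at a level
outside $J\cup\{k\}$, and hence $E_\lambda\perp w_kg_k$. Thus
$$
   \pi_k(Y)=\sum_{\lambda\in Y}|\ip{w_k(1-g_k)}{E_\lambda}|^2\leq\|1-g\|^2<\eta/2,
$$
a contradiction.
\eproof

We next collect the Diophantine results that we need. A vanishing sum is {\em minimal} if
no proper nonempty subsum vanishes. For $g\geq2$ let $X\subset\PP^g$ be the hyperplane
$x_0+\cdots+x_g=0$, let $G\subset\PP^g$ be the torus $x_0\cdots x_g\neq0$, and let $h$ be
the absolute logarithmic Weil height. A point of $X$ is {\em nondegenerate} if its
coordinates form a minimal vanishing sum. By the independence of characters, such a point
lies on no coset of positive dimension contained in $X$. Put $C=q!$.

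\begin{lem}\label{lem-2.3}
\begin{itemize}
\item[\rm(a)] In a minimal vanishing sum of at most $q$ roots of unity, the ratio of any
two terms is a $C$-th root of unity.
\item[\rm(b)] In a subgroup of $(\C^*)^n$ of rank at most one, an equation
$\pm x_1\pm\cdots\pm x_n=1$ has at most $O_n(1)$ solutions without a vanishing subsum.
\item[\rm(c)] There is an $\varepsilon_g>0$ such that $h(y)\geq\varepsilon_g$ for every
nondegenerate $y\in X(\Qb)$ that is not a torsion point of $G$.
\item[\rm(d)] For $m\geq2$ and $R\geq1$ there is a $c=c(g,m,R)$ with the following
property. Let $n_1,\dots,n_m$ be positive integers with $n_i\geq cn_{i+1}$. Let
$\chi_1,\dots,\chi_R$ be functions on $G^m$, each a quotient of two monomials of
multidegree $(n_1,\dots,n_m)$. Let $y\in(X\cap G)^m(\Qb)$ satisfy $h(y_i)\geq c$ for all
$i$. Suppose that on every product $Y=\prod Y_i$ of irreducible subvarieties with
$y_i\in Y_i\subset X$, some $\dim Y$ of the $\chi_l$ define a generically finite map of
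degree at least $\prod n_i^{\dim Y_i}$. Then
$$
   \sum_in_ih(y_i)\leq c\sum_lh(\chi_l(y)).
$$
\end{itemize}
\end{lem}

\Proof Part (a) is Mann's theorem \cite{Man65}, and (b) is a case of
\cite[Theorem 1.1]{ESS02}. Part (c) follows from Zhang's theorem \cite{Zha95} that the
height has a positive lower bound on a subvariety of $G$ with its torsion cosets removed.

Part (d) is the following case of \cite[Th\'eor\`eme 1.2]{Rem05}. Take for $\mathcal X$
the closure in $X^m\times(\PP^1)^R$ of the graph of $(\chi_l)$ over $U=(X\cap G)^m$. Let
$\mathcal N$ and $\mathcal M$ be the pullbacks to $\mathcal X$ of $\OO(n_1,\dots,n_m)$
from $X^m$ and of $\OO(1,\dots,1)$ from $(\PP^1)^R$. Then $\mathcal M$ is nef and
$\mathcal P=\mathcal N\otimes\mathcal M$ is very ample. The numerators and denominators
of the $\chi_l$ give an injection $\mathcal P\to\mathcal N^{\otimes(R+1)}$, which is an
isomorphism over $U$ and sends the Segre--Veronese coordinates to monomials. The sheaf
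$\mathcal P\otimes\mathcal M^{-1}=\mathcal N$ is generated by $(g+1)^m$ monomials. So the
parameters of R\'emond's theorem do not depend on the $n_i$. Our degree assumption gives
$\mathcal M^{\dim Y}\cdot\mathcal Y\geq\prod n_i^{\dim Y_i}$ for the closure $\mathcal Y$
of $Y\cap U$ in $\mathcal X$, which is his intersection hypothesis. His conclusion is
$h_{\mathcal N}(y)\leq c\,h_{\mathcal M}(y)$.
\eproof

\begin{lem}\label{lem-2.4}
There is a $c=c(g)$ for which the following configuration does not exist: nondegenerate
points $y_{ij}\in X(\Qb)$, $1\leq i<j\leq2g$, of height at least $c$, and positive
integers $n_{ij}$, any two of which differ by a factor of at least $c$, such that
\begin{equation}\label{2.3}
   y_{ij}^{n_{ij}}\,y_{jl}^{n_{jl}}=y_{il}^{n_{il}}\qquad(i<j<l).
\end{equation}
\end{lem}

\Proof Let $\E$ be the edge set of the complete graph on $2g$ vertices. Let $\Xi$ be the
character group of $G$, with basis $x_1/x_0,\dots,x_g/x_0$, and put
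$\Xi_\Q=\Xi\otimes\Q$. For each triangle $i<j<l$ and each basic character $\psi$,
consider the function
$$
   \chi(x)=\psi(x_{ij})^{n_{ij}}\psi(x_{jl})^{n_{jl}}\psi(x_{il})^{-n_{il}},
   \qquad x\in G^\E .
$$
It can be written as a quotient of monomials of multidegree $(n_e)_{e\in\E}$, and
$\chi(y)=1$. To reach a contradiction it therefore suffices to check the degree
assumption in Lemma \ref{lem-2.3}(d).

Let $y_e\in Y_e\subset X$ and $d_e=\dim Y_e$. Choose $d_e$ characters that are
algebraically independent on $Y_e$. Sending them to the basic monomials, we embed
$\Qb(Y_e)$ in the algebraically closed field of Hahn series over $\Qb$ with exponents in
the lexicographically ordered group $\Q^{d_e}$. The leading exponent defines a surjective
linear map $v_e:\Xi_\Q\to\Q^{d_e}$. Let $K_e$ be the union of the kernels of all maps
$v_e$ obtained in this way.

The set $K_e$ spans $\Xi_\Q$. Indeed, a hyperplane $H\subset\Xi_\Q$ is spanned by the
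characters trivial on some one-dimensional subtorus. Since $y_e$ is nondegenerate, $Y_e$
is not invariant under this subtorus, so its image in the quotient torus has dimension
$d_e$. We may thus choose the $d_e$ characters in $H$. Then $v_e(H)=\Q^{d_e}$, and
$\ker v_e\not\subset H$.

Let $\partial:\Xi_\Q^\E\to\Xi_\Q^{2g}$ be the boundary map of the graph, and regard $K_e$
as a subset of the $e$-th summand. By Rado's theorem \cite{Rad42}, in its rank form, we
can choose $\kappa_e\in K_e$ so that the vectors $\partial\kappa_e$ span a space of
dimension
$$
   \min_{F\subset\E}\Bigl(\mathop{\rm rank}\bigcup_{e\in F}\partial K_e
   +|\E\setminus F|\Bigr)
   =\min_{F\subset\E}\bigl(g(2g-c_F)+|\E\setminus F|\bigr).
$$
Here $c_F$ is the number of components of the spanning subgraph with edge set $F$. If
$c_F\geq2$ then at least $2g-1$ edges leave each component, so
$|\E\setminus F|\geq c_F(2g-1)/2\geq g(c_F-1)$. The minimum is therefore $g(2g-1)$, the
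rank of $\partial$. Hence $\ker\partial$ and the $\kappa_e$ together span $\Xi_\Q^\E$.
Fix maps $v_e$ with $v_e(\kappa_e)=0$. Then $\bigoplus v_e$ sends $\ker\partial$ onto
$\bigoplus\Q^{d_e}$. As $\ker\partial$ is spanned by triangles, there are $\dim Y$ pairs
(triangle, basic character) with linearly independent images in
$\Gamma=\bigoplus v_e(\Xi)$.

The chosen embeddings combine to an embedding of $\Qb(Y)$ in the Hahn series with
exponents in $\bigoplus\Q^{d_e}$, because together their images have transcendence degree
$\dim Y$. This gives a valuation of $\Qb(Y)$ whose value group contains $\Gamma$. The
values of the $\dim Y$ selected functions $\chi$ arise from the independent vectors above
by multiplying the $e$-th component by $n_e$. So they generate a subgroup of $\Gamma$ of
finite index at least $\prod n_e^{d_e}$. It follows that these functions are
algebraically independent, and that this subgroup is the value group of the field they
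generate. The degree of a field extension is at least its ramification index, which gives
the required bound.
\eproof

For the next two lemmas let $b=P/Q>1$, with $P,Q$ coprime positive integers.

\begin{lem}\label{lem-2.5}
An orthogonal set that contains no cyclotomically orthogonal pair has cardinality bounded
in terms of $b$ and $q$.
\end{lem}

\Proof Let $\lambda_1,\lambda_2,\dots$ be a very large finite set of this kind. We shall
pass to large subsets several times. For $i<j$ choose a level $k_{ij}$ at which
$\lambda_i,\lambda_j$ are orthogonal, and split the corresponding sum into minimal
vanishing subsums. As the zero is not cyclotomic, one of them,
\begin{equation}\label{2.4}
   \sum_{a\in B}e\bigl(b^{-k_{ij}}(\lambda_i-\lambda_j)\cdot a\bigr)=0,
\end{equation}
has $(\lambda_i-\lambda_j)\cdot(a-a')\notin\Q$ for some $a,a'\in B$. In particular
$|B|\geq3$. By Ramsey's theorem we may take $B$ to be the same for all pairs. By the
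canonical Ramsey theorem \cite{ErRa50} we may assume that $k_{ij}$ is constant, or is an
injective function of $i$, of $j$, or of the pair $(i,j)$. It cannot be constant, since
$L^2(\D)$ has dimension $q$. Reversing the order exchanges the second and third
possibilities. Two cases remain.

\medskip\noindent
{\it Case 1: $k_{ij}=k_i$, with the $k_i$ distinct.}
Call the first $s$ indices early and the others late, where $s$ is large in terms of $q$.
Fix a translation-invariant total order on the $\Q$-vector space $\R/\Q$. By Ramsey's
theorem we may assume that the elements $(\lambda_{j'}-\lambda_j)\cdot a+\Q$, $a\in B$,
are ordered in the same way for all late $j<j'$. This divides $B$ into classes
$B_1<\cdots<B_r$ on which these elements are equal, and $r\geq2$.

For early $i$, let $V_{il}$ be the span of the vectors $u_{k_i}(\lambda_j)|_{B_l}$ with
$j$ late. Colour the sets of at most $q+1$ late indices by the ranks of these vectors,
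for all $i$ and $l$, and apply Ramsey's theorem again. We may then assume that any
$\dim V_{il}$ of the vectors form a basis of $V_{il}$. Keep $rq$ late indices. For each
early $i$, choose sets $J_1<\cdots<J_r$ of late indices and sets $B_l'\subset B_l$ with
$|J_l|=|B_l'|=\dim V_{il}$, such that the matrix
$[e(b^{-k_i}\lambda_j\cdot a)]$ has a nonzero minor on each $J_l\times B_l'$.

Its minor on $\bigcup J_l\times\bigcup B_l'$ must vanish. Otherwise the late vectors
$u_{k_i}(\lambda_j)|_B$ would span $\bigoplus_lV_{il}$. Then $u_{k_i}(\lambda_i)|_B$
would be orthogonal to $V_{i1}$, contrary to the minimality of (\ref{2.4}). Thus
\begin{equation}\label{2.5}
   \sum_\sigma\pm\,e(b^{-k_i}t_\sigma)=0,\qquad
   t_\sigma=\sum_j\lambda_j\cdot\sigma(j),
\end{equation}
where $\sigma$ runs over the bijections $\bigcup J_l\to\bigcup B_l'$. Call $\sigma$
sorted if $\sigma(J_l)=B_l'$ for all $l$. Exchanging two values of $\sigma$ in the same
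class does not change $t_\sigma+\Q$. Exchanging two values whose classes are in the wrong
order increases it. Hence $t_\sigma-t_{\sigma'}\notin\Q$ if $\sigma$ is sorted and
$\sigma'$ is not.

The sorted terms in (\ref{2.5}) add up, apart from sign, to the product of the $r$
nonzero minors. So some minimal vanishing subsum contains both a sorted and an unsorted
term. Dividing by the sorted term gives a solution of an equation as in Lemma
\ref{lem-2.3}(b), in the group
$\{(e(\theta(t_{\sigma'}-t_\sigma)))_{\sigma'}:\theta\in\Q\}$ of rank one. There are
$O_q(1)$ choices for the rows, the columns, the subsum and $\sigma$. For a fixed choice,
distinct $i$ give distinct solutions, since the $k_i$ are distinct and some
$t_{\sigma'}-t_\sigma$ is irrational. Hence $s=O_q(1)$, a contradiction.

\medskip\noindent
{\it Case 2: all $k_{ij}$ are distinct.}
Let $K$ be large. Among $M$ vertices there are $O(KM^2)$ pairs of edges whose levels
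differ by less than $K$, and each such pair involves at least three vertices. Passing to
a random subset of prescribed size, we may assume that there are none.

Put $g=|B|-1$. The terms of (\ref{2.4}) are the coordinates of a nondegenerate point
$y_{ij}\in X(\C)$ with $y_{ij}^C\neq1$. These points satisfy (\ref{2.3}) with the
integers $n_{ij}=Q^\kappa b^{k_{ij}}$, where $\kappa=\max k_{ij}$. All these properties
are expressed by polynomial equations and inequations over $\Q$. By the Nullstellensatz
we may therefore take the $y_{ij}$ to be algebraic. By Lemma \ref{lem-2.3}(a) they are
not torsion points, so $h(y_{ij})\geq\varepsilon_g$.

Let $c$ be as in Lemma \ref{lem-2.4}. If all three edges of a triangle had height less
than $c$, then by (\ref{2.3}) the edge with the largest exponent would have height at
most $2gc\,b^{-K}<\varepsilon_g$. So by Ramsey's theorem there are $2g$ vertices all of
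whose edges have height at least $c$. For $b^K\geq c$ this contradicts Lemma
\ref{lem-2.4}.
\eproof

Cyclotomic zeros fall into finitely many types. Given such a zero $\xi$, split the sum
over each of its classes into minimal vanishing subsums. Let $z_1,\dots,z_s$ list the
differences of digits that belong to a common subsum, and put
$x(\lambda)=C(\lambda\cdot z_1,\dots,\lambda\cdot z_s)$. By Lemma \ref{lem-2.3}(a),
$x(\xi)\in\Z^s$, and its residue $\zeta$ modulo $C$ is nonzero. The partition of $\D$ and
the residue $\zeta$ form a {\em type} $\tau$, and we write $x=x_\tau$. We say that
$\lambda,\lambda'$ are {\em $\tau$-related at level} $k\geq1$ if
$$
   b^{-k}x_\tau(\lambda-\lambda')\in\pm\zeta+C\Z^s.
$$
There are $O_q(1)$ types. A pair is cyclotomically orthogonal at level $k$ if and only if
it is $\tau$-related at level $k$ for some $\tau$.

\begin{lem}\label{lem-2.6}
The ordered pairs of points of $\R^d$ can be coloured with $O_{b,q}(1)$ colours so that
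the following holds. Let $\lambda_0,\dots,\lambda_n$ be a path whose edges
$(\lambda_i,\lambda_{i+1})$ all have the same colour, and suppose that three of its
vertices are pairwise $\tau$-related. Whenever two vertices are $\tau$-related at level
$k$,
\begin{itemize}
\item[\rm(a)] every edge between them has $x_\tau(\lambda_{i+1}-\lambda_i)\in b^k\Z^s$;
\item[\rm(b)] some edge between them is $\tau$-related at level $k$.
\end{itemize}
\end{lem}

\Proof It is enough to construct a colouring for one type, and then take the common
refinement. Let $x=x_\tau$ and $\OO=\Z[1/Q]$. Write $C=C_PC_QC_0$, where $C_P\,|\,P^c$
and $C_Q\,|\,Q^c$ for some $c\geq1$, and $\gcd(C_0,PQ)=1$. For $0\neq y\in\OO^s$ set
$$
   \alpha(y)=\max\{i:\ y\in P^i\OO^s\},\qquad
   \beta(y)=\min\{i\in\Z:\ y\in Q^{-i}\Z^s\}.
$$
If $Q=1$ we put $\beta=-\infty$ and omit it from the colouring. For $k\geq1$, we have
$y\in b^k\Z^s$ if and only if $\beta(y)\leq k\leq\alpha(y)$.

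Order the cosets of $\OO^s$ in $\R^s$ linearly. If $x(\lambda)$ and $x(\lambda')$ lie in
different cosets, the colour of $(\lambda,\lambda')$ records which is larger. Pairs with
$x(\lambda)=x(\lambda')$ get a third colour. A path in one of these three colours has no
$\tau$-related vertices. For the remaining pairs, consider the inclusions
$$
   P^{i+1}\OO^s\subset P^i\OO^s,\qquad Q^{1-i}\Z^s\subset Q^{-i}\Z^s,\qquad
   C_0\OO^s\subset\OO^s .
$$
In each case, number the cosets of the smaller group within each coset of the larger
group in $\R^s$. Put $y=x(\lambda'-\lambda)$. The colour records $\alpha(y)$ and
$\beta(y)$ modulo $2c$. It also records the numbers of the cosets of $x(\lambda)$ and
$x(\lambda')$ for the three inclusions, with $i=\alpha(y)$ in the first and $i=\beta(y)$
in the second.

Consider a monochromatic path with at least two edges, and put
$y_i=x(\lambda_{i+1}-\lambda_i)$. Consecutive edges share a vertex, so the two numbers
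for the third inclusion agree, and all $y_i\in C_0\OO^s$. On any segment of the path, an
edge with minimal $\alpha$ moves from the coset with one prescribed number to the coset
with another, while the other edges do not change that coset. So there is exactly one
such edge, and on the other edges $\alpha$ is larger by at least $2c$. The same holds for
the maximum of $\beta$. In particular, the sum $y$ of the $y_i$ over the segment has
$$
   \alpha(y)=\min\alpha(y_i),\qquad\beta(y)=\max\beta(y_i).
$$
This proves (a).

Suppose that the ends of the segment are $\tau$-related at level $k$. The integer vectors
$b^{-k}y_i$ are all divisible by $C_0$. All but one are divisible by $C_P$, and all but
one by $C_Q$. If $\zeta\equiv0\pmod{C_Q}$ then, by considering their sum, we see that
they are all divisible by $C_Q$. So the edge with minimal $\alpha$ is $\tau$-related at
level $k$. The case $\zeta\equiv0\pmod{C_P}$ is symmetric.

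In the remaining case, every $\tau$-related pair has
$\alpha(y)-2c<\beta(y)\leq\alpha(y)$. Three pairwise related vertices give adjacent
segments with sums $y',y''$, and $|\alpha(y')-\alpha(y'')|\geq2c$. Then
$$
   \beta(y'+y'')>\max\{\alpha(y'),\alpha(y'')\}-2c\geq\alpha(y'+y''),
$$
so the outer vertices are not related. This case therefore does not occur.
\eproof

We shall use the Gallai--Roy argument twice, in the following form.
\begin{itemize}
\item[$(*)$] {\it If the edges of an acyclic directed graph have $r$ colours, and no
monochromatic directed path has $\ell$ edges, then the vertex set is a union of $\ell^r$
independent sets.}
\end{itemize}
To see this, label each vertex with the lengths of the longest paths of each colour that
end there.

\bigskip\noindent
{\bf Proof of Theorem \ref{theo-1.3}.}~~Order the orthogonal set linearly. Join $\lambda$
to $\lambda'>\lambda$ if the pair is not cyclotomically orthogonal, and colour the edges
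by Lemma \ref{lem-2.6}. By Lemma \ref{lem-2.5} and Ramsey's theorem, a sufficiently long
monochromatic path has three pairwise $\tau$-related vertices for some $\tau$. By Lemma
\ref{lem-2.6}(b), one of its edges is then $\tau$-related, contrary to the definition of
an edge. So monochromatic paths have length $O_{b,q}(1)$, and $(*)$ applies.
\eproof

\bigskip\noindent
{\bf Proof of Theorem \ref{theo-1.2}.}~~By Lemma \ref{lem-2.2}, $b$ is rational.

\medskip\noindent
(a)~~It suffices to show that $b^2\in\Z$. Passing to $(b^2,\D_2)$, we may suppose that
$b=P/Q>1$ in lowest terms, with $Q\geq2$, and seek a contradiction. Put
$$
   |\lambda|_\D=\max_{z\in\D-\D}|\lambda\cdot z|,\qquad
   t(\lambda)=\lfloor\log_b|\lambda|_\D\rfloor .
$$
Let $\Lambda'\subset\Lambda$ be cyclotomically orthogonal, fix $k$, and set
$$
   \Lambda'_n=\{\lambda\in\Lambda':\ \pi_k(\lambda)>0,\ n\leq t(\lambda)<2n\}.
$$
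We shall prove that, for some $\delta>0$ and all large $n$,
\begin{equation}\label{2.6}
   \pi_k(\Lambda'_n)\leq n^{-\delta}\quad\mbox{uniformly in $k$}.
\end{equation}
If $\pi_k(\lambda)>0$ then $m_\D(b^{-k}\lambda)=0$, so $|\lambda|_\D\geq b^k/4$. Summing
(\ref{2.6}) over powers of two $n\geq k/4$ therefore gives $\pi_k(\Lambda')\to0$. By
Theorem \ref{theo-1.3} it follows that $\pi_k(\Lambda)\to0$, which is the desired
contradiction. All constants below depend only on $b$ and $q$.

\medskip\noindent
{\it Claim 1: There is an integer $L$ such that, if $t=t(\lambda)$ and $u\geq1$ is an
integer, then}
$$
   \prod_{t-Lu<j\leq t-2u}|m_\D(b^{-j}\lambda)|^2\leq\tfrac14 .
$$

\noindent
{\it Proof of Claim 1.} This is the usual argument; compare \cite[Lemma 3.3]{Li26}. Let
$n_j$ be the integer nearest to $b^{-j}|\lambda|_\D$, and call $j$ good if the distance
between them is less than $1/(P+Q)$. If $j$ and $j+1$ are good then $Qn_j=Pn_{j+1}$. So
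if all $j\in[t-\kappa u,t-u]$ are good, then $Q^{(\kappa-1)u}$ divides $n_{t-u}$, while
$1\leq n_{t-u}\leq b^{u+1}+1$. This is impossible for a large constant integer $\kappa$.
At a level that is not good, $|m_\D(b^{-j}\lambda)|$ is at most a constant less than $1$.
Take $L$ so large that the range of the product contains enough disjoint intervals of
the form $[t-\kappa u',t-u']$.
\esubproof

\noindent
{\it Claim 2: $\Lambda'_n$ is a union of $(\log n)^{O(1)}$ sets with the following
property. Any two elements $\lambda,\lambda'$ of the same set with
$t=t(\lambda)>t'=t(\lambda')$ are cyclotomically orthogonal at a level $j$ such that}
\begin{equation}\label{2.7}
   t'-j\geq(L+1)(t-t').
\end{equation}

\noindent
{\it Proof of Claim 2.} Join $\lambda'$ to $\lambda$ if $t'<t$ and there is no such
level. Colour the edges by Lemma \ref{lem-2.6}. By $(*)$ it suffices to show that a
monochromatic path has length $\ell\leq(\log n)^{O(1)}$.

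Every two vertices are related by some type. Among a bounded number of equally spaced
vertices, Ramsey's theorem gives three that are pairwise $\tau$-related for one $\tau$.
Two of them bound a segment of length $\gg\ell$; let them be related at level $j_0$.
Consider an edge $(\lambda',\lambda)$ of this segment which is $\tau$-related, say at
level $j$. By Lemma \ref{lem-2.6}(a), $x_\tau(\lambda-\lambda')$ is a nonzero vector in
$$
   b^j\Z^s\cap b^{j_0}\Z^s=b^{\max(j,j_0)}Q^{|j-j_0|}\Z^s .
$$
Its size is $O(b^t)$. Hence $t-j_0\geq-O(1)$ and $|j-j_0|\log_bQ\leq t-j+O(1)$. Since
(\ref{2.7}) fails, $t-j<(L+2)(t-t')$. Therefore $t-j_0\leq c(t-t')$ for a constant $c>1$,
that is,
$$
   t'-j_0\leq(1-1/c)(t-j_0).
$$
Along the path the integers $t(\lambda)-j_0$ increase strictly and stay below $2n$. So
the segment has only $O(\log n)$ edges that are $\tau$-related.

Deleting them leaves a subpath with $\gg\ell/\log n$ vertices. By Lemma
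\ref{lem-2.6}(b), no two of its vertices are $\tau$-related. Repeat the argument on the
subpath as long as it is long enough. Each step eliminates a type, so there are $O(1)$
steps, and $\ell\leq(\log n)^{O(1)}$.
\esubproof

Let $K>L+1$ be a large constant integer, and define $M$ by $K^{M+1}\leq n<K^{M+2}$. For
$\lambda\in\Lambda'_n$ and $1\leq i\leq M$, put
$t_i(\lambda)=\lfloor t(\lambda)/K^i\rfloor$ and
\begin{gather*}
   I_i(\lambda)=\{j\in\Z:\ (t_i(\lambda)-L)K^i<j\leq(t_i(\lambda)-1)K^i\},\\
   p_i(\lambda)=\prod_{j\in I_i(\lambda)}|m_\D(b^{-j}\lambda)|^2 .
\end{gather*}
Then
\begin{equation}\label{2.8}
   K^i\leq t(\lambda)-j<(L+1)K^i\quad\mbox{for } j\in I_i(\lambda).
\end{equation}
So for each $\lambda$ these are disjoint intervals of positive levels, and
$p_i(\lambda)\leq1/4$ by Claim 1. Subdivide the sets of Claim 2 according to the parities
of $t_1,\dots,t_M$, and according to an index $i_0$ such that $k\notin I_i(\lambda)$ for
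$i\neq i_0$. This produces at most $M2^M(\log n)^{O(1)}$ sets. Since $M\asymp\log n$, the
next claim proves (\ref{2.6}).

\medskip\noindent
{\it Claim 3: Each of these sets $Y$ satisfies $\pi_k(Y)\leq M^r4^{r+1-M}$, where
$r=|\D-\D|$.}

\medskip\noindent
{\it Proof of Claim 3.} Let $S=\{1,\dots,M\}\setminus\{i_0\}$. By Lemma
\ref{lem-2.1}(c), $p_i(\lambda)>0$ for $i\in S$ and $\lambda\in Y$. For an interval $I$
of levels put $\Gamma(I)=C^{-1}P^{\min I}Q^{-\max I}\Z$.

For a map $\sigma:\D-\D\to S\cup\{0\}$, we modify $E_\lambda$ as follows. For each
$i\in S$, replace the factor $U=\bigotimes_{j\in I_i(\lambda)}u_j(\lambda)$ by
$$
   1\quad\mbox{if $|\sigma^{-1}(i)|$ is even},\qquad
   \frac{U}{\ip{U}{1}}-1\quad\mbox{if $|\sigma^{-1}(i)|$ is odd}.
$$
Call the result $E^\sigma_\lambda\in\HH$. Let the label $[\sigma,\lambda]$ consist of
$\sigma$ together with, for each $z$ such that $\sigma(z)\neq0$, the interval
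$I=I_{\sigma(z)}(\lambda)$ and the coset $\lambda\cdot z+\Gamma(I)$. Take orthonormal
vectors ${\bf e}_{[\sigma,\lambda]}$ indexed by the labels, and define
$$
   F_\lambda=\sum_\sigma E^\sigma_\lambda\otimes{\bf e}_{[\sigma,\lambda]}.
$$

We show that the $F_\lambda$, $\lambda\in Y$, are orthogonal. Let $\lambda\neq\lambda'$,
with $t=t(\lambda)\geq t'=t(\lambda')$. Choose a level $j$ at which they are
cyclotomically orthogonal, subject to (\ref{2.7}) if $t>t'$. If $j$ lies in none of the
intervals $I_i(\lambda),I_i(\lambda')$ with $i\in S$, then
$E^\sigma_\lambda\perp E^\sigma_{\lambda'}$ for every $\sigma$, and we are done.

Otherwise $j$ lies in one of them, with index $i$, and (\ref{2.7}) and (\ref{2.8}) give
$t-t'<K^i$. Since the parities agree, $I_i(\lambda)=I_i(\lambda')=:I$. The two original
factors on $I$ are orthogonal. So the two modified factors on $I$ have inner product
$(-1)^{|\sigma^{-1}(i)|}$. As the zero is cyclotomic, there is a $z\in\D-\D$ with
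$$
   0\neq x:=(\lambda-\lambda')\cdot z\in C^{-1}b^j\Z\subset\Gamma(I).
$$
Thus the $z$-entries of the two labels agree when $\sigma(z)=i$. They cannot agree when
$\sigma(z)=i'\in S\setminus\{i\}$. If they did, write $\{i,i'\}=\{i_1<i_2\}$,
$j_1=\min I_{i_1}(\lambda)$ and $j_2=\max I_{i_2}(\lambda)$. Then
$Cx\in P^{j_1}Q^{-j_2}\Z$, so by (\ref{2.8})
$$
   2Cb^{t+1}\geq|Cx|\geq b^{j_1}Q^{j_1-j_2}
   \geq b^t\bigl(b^{-L-1}2^{K-L-1}\bigr)^{K^{i_1}} .
$$
This is false for large $K$. Hence only maps with $\sigma(z)\in\{0,i\}$ contribute to
$\ip{F_\lambda}{F_{\lambda'}}$. Switching $\sigma(z)$ between $0$ and $i$ changes the
sign of the contribution and nothing else, so the sum is zero.

There are $M^r$ maps $\sigma$. Each has at most $r$ indices $i$ with $|\sigma^{-1}(i)|$
odd, and the corresponding factors have squared norm $1/p_i(\lambda)-1$. Therefore
$$
   \|F_\lambda\|^2\prod_{i\in S}p_i(\lambda)\leq M^r4^{r+1-M}.
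$$
For $\sigma\equiv0$ the label does not depend on $\lambda$. If ${\bf e}_0$ is its vector,
then $|\ip{w_k\otimes{\bf e}_0}{F_\lambda}|^2=\pi_k(\lambda)/\prod_{i\in S}p_i(\lambda)$.
Bessel's inequality for the system $F_\lambda/\|F_\lambda\|$ proves the claim, and with
it part (a).
\esubproof

\noindent
(b)~~We first treat a single digit set, assuming that $b>1$.

\medskip\noindent
{\it Claim 4: Let $W\subset\R^d$ be a subspace with $Z:=(\D-\D)\cap W\neq\{0\}$. Then
there is a $\xi\in\R^d$ with $\{0\}\neq\xi\cdot Z\subset\Q$.}

\medskip\noindent
{\it Proof of Claim 4.} Suppose instead that $\xi\cdot Z\subset\Q$ only for $\xi$ in
$V=Z^\perp$. The function $\varphi(t)=e(t){\bf 1}_\Q(t)$ is positive definite on $\R$,
regarded as a discrete group. Hence for $\omega,\omega'\in\D^n$ the function
$$
   \Phi_{\omega\omega'}(\xi)=\prod_{j=1}^n
   \varphi\bigl(b^{-j}\xi\cdot(\omega_j-\omega'_j)\bigr)
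$$
is positive definite on $\R^d$. Call $(\omega,\omega')$ rich if the $\Q$-span of the
$\omega_j-\omega'_j$ contains $Z$, and poor otherwise. For a rich pair,
$\Phi_{\omega\omega'}$ vanishes off $V$.

A fibre is a nonempty intersection of $\D$ with a coset of $W$, and a box is a product of
$n$ fibres. Fix $0<\varepsilon<1$, and fix a box $R$ in which every fibre occurs at least
$\lfloor n/q\rfloor$ times. Let $R'$ be any box. Each fibre $F$ of $R$ faces some one
fibre $F'$ of $R'$ in at least $\lfloor n/q\rfloor/q$ positions. If, for each $F$, all
pairs in $F'\times F$ occur in these positions, then $(\omega,\omega')\in R'\times R$ is
rich. So for large $n$ the proportion $\theta(R')$ of poor pairs in $R'\times R$ is at
most $\varepsilon$, for every $R'$.

Give the poor pairs in $R'\times R$ the weight $c_{\omega\omega'}=1$, and the rich pairs
the weight $(\varepsilon-\theta(R'))/(1-\theta(R'))\geq0$. The average weight on
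$R'\times R$ is then $\varepsilon$. Put
$$
   \Psi_0=\frac1{|R|}\sum_{\omega'\in R}\sum_{\omega\in\D^n}\Phi_{\omega\omega'},\qquad
   \Psi=\frac1{|R|}\sum_{\omega'\in R}\sum_{\omega\in\D^n}
        c_{\omega\omega'}\Phi_{\omega\omega'} .
$$
Off $V$ we have $\Psi=\Psi_0$. On $V$ we have $\Psi=\varepsilon\Psi_0$, since there
$\Phi_{\omega\omega'}$ depends only on the box containing $\omega$. In particular
$\Psi(0)=\varepsilon q^n$. The pairs with $\omega=\omega'$ are poor, so $\Psi-1$ is
positive definite. Finally, the inner sum in $\Psi_0$ is the product over $j\leq n$ of
the sums $\sum_a\varphi(b^{-j}\xi\cdot(a-\omega'_j))$. Hence $\Psi_0(\xi)=\Psi(\xi)=0$
whenever $b^{-j}\xi$ is a cyclotomic zero for some $j\leq n$.

Let $\Lambda'\subset\Lambda$ be cyclotomically orthogonal. For distinct
$\lambda,\lambda'\in\Lambda'$ we have
$\Psi(\lambda-\lambda')\ip{E^{>n}_\lambda}{E^{>n}_{\lambda'}}=0$. By the Schur product
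theorem, every finite sum over $\Lambda'$ satisfies
$$
   \Bigl\|\sum_\lambda c_\lambda E^{>n}_\lambda\Bigr\|^2
   \leq\sum_{\lambda,\lambda'}c_\lambda\overline{c_{\lambda'}}\,
      \Psi(\lambda-\lambda')\ip{E^{>n}_\lambda}{E^{>n}_{\lambda'}}
   =\varepsilon q^n\sum_\lambda|c_\lambda|^2 .
$$
By duality, $\sum_{\lambda\in\Lambda'}|\ip{1}{E^{>n}_\lambda}|^2\leq\varepsilon q^n$.
Theorem \ref{theo-1.3} and Lemma \ref{lem-2.1}(b) now give $1\leq T\varepsilon$, which is
false for small $\varepsilon$.
\esubproof

We return to $b=N\in\Z$, of either sign. The sets $\D_n$ increase, and
$\Delta=\bigcup_n(\D_n-\D_n)$ lies in the finitely generated group spanned by $\D$. So
for any subspace $W$, the group generated by $\Delta\cap W$ is already generated by
$(\D_n-\D_n)\cap W$ for some even $n$. If $\Delta\cap W\neq\{0\}$, apply Claim 4 to
$(N^n,\D_n)$ and clear denominators. This gives a $\xi$ with
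$\{0\}\neq\xi\cdot(\Delta\cap W)\subset\Z$.

Start with $W_0=\R^d$. Choose such a vector $\xi_i$ for $W_{i-1}$, and put
$W_i=W_{i-1}\cap\xi_i^\perp$. The dimension drops at each step, so the $\xi_i$ are
independent and $\Delta\cap W_r=\{0\}$ for some $r\leq d$. This proves (b).

\medskip\noindent
(c)~~By (b), distinct points of $\bigcup_n\D_n$ are at least $1/\max|\xi_i|$ apart. Also
$|\D_n|=q^n$ for all $n$. For maps with a common expanding matrix and $0\in\D$, uniform
discreteness together with this equality is equivalent to the open set condition
\cite[Theorem 4.4]{HeLa08}. Since the weights are equal, the statement about Hausdorff
measure follows from \cite{Hut81}.
\eproof

\bigskip\noindent
{\bf Proof of Theorem \ref{theo-1.4}.}~~Assume $0\in\D$, and put
$\D_k=\D+A\D+\cdots+A^{k-1}\D$. By \cite{DeCh21} the weights are equal and $|\D_k|=q^k$.
The measure has the form (\ref{1.1}) with ratio $1/b$ and digit set $\D_n$. By Theorem
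\ref{theo-1.2}, $b\in\Z$ and $\bigcup_k\D_{kn}=\bigcup_k\D_k$ is uniformly discrete. Now
apply \cite[Theorem 4.4]{HeLa08}.
\eproof

\section{Examples and Open Questions}

The conditions of Theorem \ref{theo-1.2} are not sufficient, as the middle third Cantor
measure shows \cite{JoPe98}. The first two examples explain the form of part (b).

\begin{exam}\label{ex-3.1}
{\rm This is a sheared square of the kind considered by Kenyon \cite{Ken92}. Let $N=3$
and $\D=\{(i,j+t_i):0\leq i,j\leq2\}$, where $t_0=t_2=0$ and $t_1$ is irrational. With
equal weights, $\mu$ is Lebesgue measure on
$$
   \{(x,y):\ 0\leq x\leq1,\ f(x)\leq y\leq f(x)+1\},\qquad
   f\Bigl(\sum i_k3^{-k}\Bigr)=\sum t_{i_k}3^{-k}.
$$
This set tiles the plane by $\Z^2$, so $\Z^2$ is a spectrum. The group generated by $\D$
contains $(0,1)$ and $(0,2t_1)$, so $\D$ lies in no lattice. Part (b) holds with
$\xi_1=(1,0)$ and $\xi_2=(0,1)$.}
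\eproof
\end{exam}

\begin{exam}
{\rm Let $\D'\subset\Z^r$ generate a spectral measure with ratio $1/N$ and spectrum
$\Lambda'$. For any map $f:\D'\to\R^{d-r}$, put $\D=\{(a,f(a)):a\in\D'\}$. By Lemma
\ref{lem-2.1}(a), the measure generated by $\D$ has the spectrum $\Lambda'\times\{0\}$.
So some coordinates of the digits may be entirely arbitrary.}
\eproof
\end{exam}

\begin{exam}
{\rm If $\D-\D$ generates a dense subgroup of $\R^d$, then by part (b) no choice of ratio
and weights gives a spectral measure. For instance, let $\D=\{0,1\}^d+\{0,v\}$, where
$1,v_1,\dots,v_d$ are linearly independent over $\Q$. For even $N$ the equal-weight
measure has infinite orthogonal sets, and it is a convolution of $d+1$ spectral measures
on lines. Nevertheless it has no spectrum.}
\eproof
\end{exam}

We have not proved the Deng--Chen conjecture for a general expanding matrix $A$ in
dimension $d\geq3$. Our argument uses the scalar form of $A$ in an essential way. The
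exponents in (\ref{2.3}) would become integer matrices whose singular values have very
different sizes, and the degree estimate of Lemma \ref{lem-2.4} would not apply. If $A$
has a transcendental eigenvalue, the phases at different levels need not satisfy any
multiplicative relation at all. Does Theorem \ref{theo-1.3} remain true for integer
matrices? We expect the conclusion of Theorem \ref{theo-1.2} to hold in the following
form.

\begin{conj}
Let $A$ be a real expanding matrix, and suppose that the maps $A^{-1}(x+a)$, $a\in\D$,
generate a spectral measure in $\R^d$. Let $\Delta$ be the set of finite sums
$\sum_{k\geq0}A^kz_k$ with $z_k\in\D-\D$. Then there are $A$-invariant subspaces
$\R^d=W_0\supset W_1\supset\cdots\supset W_r$ such that
\begin{itemize}
\item[\rm(a)] for each $i$, the image of $\Delta\cap W_{i-1}$ generates a lattice in
$W_{i-1}/W_i$;
\item[\rm(b)] $\Delta\cap W_r=\{0\}$.
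\end{itemize}
\end{conj}

\end{document}
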